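\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\Omin}{\mathcal O_{\mathrm{min}}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}

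\begin{document}
\title[Quaternionic K\"ahler Orbifolds]{Quaternionic K\"ahler Orbifolds
and Shared Nilpotent Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We classify (i)~projective varieties with quotient singularities that
  carry a complex contact form with values in an ample line bundle,
  (ii)~compact quaternionic K\"ahler orbifolds of dimension~$4n$ and
  positive scalar curvature whose isotropy groups lie in~$\SP(n)$.  All are
  finite quotients of homogeneous manifolds, and the groups that occur are
  those associated to the shared orbits of Brylinski \&\ Kostant.  No
  symmetry is assumed, and there is no condition on the dimension or the
  structure of the singular set.  The non-singular case is the recently
  proved conjecture of LeBrun \&\ Salamon.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:introduction}
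An orbifold~$M$ of dimension~$4n$ is quaternionic K\"ahler if it is locally
the quotient of a quaternionic K\"ahler manifold by a finite group of
automorphisms.  Its isotropy groups are then subgroups of $\SP(n)\SP(1)$.
They lie in~$\SP(n)$ exactly when they act trivially on the twistor spheres,
so that the twistor space~$Z$ is an ordinary two-sphere bundle over the
underlying space of~$M$.  If $M$ is also compact with positive scalar
curvature, then $Z$ is a projective variety with quotient singularities, and
its contact form takes values in an ample line bundle.

The purpose of this paper is to determine all such varieties and orbifolds.
We prove that each variety is a finite quotient of a projectivised minimal
nilpotent orbit (Theorem~\ref{thm:contact}) and that each orbifold is a
finite quotient of a Wolf space (Theorem~\ref{thm:qK}).  In particular, the
metric is always locally symmetric.  The singular examples are listed in
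Table~\ref{tab:list}.

For manifolds these statements were conjectured by LeBrun \&\
Salamon~\cite{LS}.  Many of the early results assumed a large symmetry
group.  Beauville~\cite{Beauville} treated contact manifolds with reductive
symmetry group and generically finite moment map.  Dancer \&\
Swann~\cite{DS} combined his work with the shared orbits of Brylinski \&\
Kostant~\cite{BK} to settle the case of cohomogeneity one under a
semi-simple group, and pointed out the difficulty of carrying these methods
over to orbifolds.  The conjecture has now been proved by
OpenAI~\cite{OpenAI} and by Hu, Liu \&\ Wan~\cite{HLW1,HLW2}; see also the
account of Fu~\cite{Fu}.  Singular contact varieties were studied by
\'Smiech~\cite{Smiech}, who classified the projective threefolds.

The proofs for manifolds use the conics introduced by
Wi\'sniewski~\cite{Wisniewski}.  A conic through two points of~$Z$ defines a
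tensor at that pair of points.  This tensor stays bounded when the conic
breaks into two lines, and so gives rise to global vector fields.  In an
orbifold a conic may break at a point where the two lines have non-trivial
monodromy, and the tensor may then have a pole.  A dimension count does not
help: these degenerations have expected codimension one, however small the
singular set is.

Our main task is to exclude them.  We show that the tangent vectors of two
such \emph{twisted lines} are orthogonal for the Levi form wherever the
lines meet in the smooth locus (Proposition~\ref{prop:orthogonal}).  This
forces the twisted lines into the leaves of a foliation, and produces an
effective divisor with degree zero on all of them.  A conic, on the other
hand, has positive degree on every effective divisor.  This argument
occupies \S\S\ref{sec:lines} and~\ref{sec:twisted}.
In~\S\ref{sec:conics} we adapt the method of \cite{OpenAI,HLW1,HLW2,Fu},
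and in~\S\ref{sec:existence} we construct conics when no metric is given.

It turns out that the shared orbits, which enter \cite{Beauville}
and~\cite{DS} through the moment map, account for all the singular examples,
even though we begin with no symmetry at all.

\section{Hypotheses}
\label{sec:hypotheses}
Let $Z$ be a normal complex projective variety of dimension
$2n+1\geqslant3$ with quotient singularities, and write $Z_0$ for its smooth
locus.  Let $L$ be an ample line bundle on~$Z$ and $\theta$ an $L$-valued
holomorphic one-form on~$Z_0$ such that $\theta\wedge(d\theta)^n$ has no
zeros.  We call $Z$ a \emph{Fano contact orbifold}.  Note that $Z$ is
$\mathbb Q$-factorial and log terminal, with $-K_Z=(n+1)L$.  Degrees of
curves are taken with respect to~$L$.

Locally $Z=U/G$, with $U$ smooth and $G$ a finite group acting freely in
codimension one.  These charts define a smooth Deligne--Mumford
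stack~$\cZ$, whose tangent bundle we denote by~$T$.  By Hartogs' Theorem,
$\theta$ extends to a contact form on~$\cZ$.  Since $L$ comes from~$Z$, each
isotropy group acts trivially on the fibre of~$L$, and hence symplectically
on $D=\ker\theta$.  The fixed set of an element of~$G$ is therefore a
contact submanifold of~$U$.

Let $\cY\to\cZ$ be the complement of the zero section in~$L^{-1}$.  The
form $\theta$ gives a one-form $\lambda$ of weight one on~$\cY$, and
$\omega=d\lambda$ is symplectic.  The $\C^*$-invariant vector fields
on~$\cY$ are the sections of a bundle $\cT$ on~$\cZ$.  If $e$ is the Euler
field, then
\begin{equation*}
  \cT/\langle e\rangle=T,\qquad \omega\colon\Lambda^2\cT\to L,\qquad
  \omega(e,\cdot)=\theta .
\end{equation*}

We use the twisted stable maps of Abramovich \&\ Vistoli~\cite{AV}.  Such a
map to~$\cZ$ has as domain a nodal curve, with cyclic isotropy allowed only
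at nodes and marked points.  It is injective on isotropy groups, and the
underlying map to~$Z$ is stable.  For given genus, degree and number of
marked points, these maps form a proper stack with projective coarse space,
and only finitely many have the same underlying stable map.  This also holds
in characteristic~$p$ if $p$ does not divide the orders of the isotropy
groups.  For the evaluation maps, deformation theory and Riemann--Roch
formula, see~\cite{AGV}.

We need the following form of bend-and-break, valid in any characteristic.

\begin{lemma}
  \label{lem:bb}
  Let $P\to W$ be a $\PP^1$-bundle over a smooth projective curve and let
  $P\to Z$ be a morphism which is non-constant on the fibres and contracts a
  section~$\sigma$.  If the image is a surface, then $\sigma^2<0$.  If a
  second section~$\sigma'$ is contracted, then after a finite base change
  the family of maps, with its two sections, is constant.
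\end{lemma}

\begin{proof}
  Let $F$ be a fibre and $\delta=L\cdot F$.  Numerically
  $L\equiv\delta(\sigma-\sigma^2F)$, so $\sigma^2=-L^2/\delta^2$.  This
  gives the first claim.  For the second, $\sigma'-\sigma$ is numerically a
  multiple of~$F$ and has degree zero.  Thus
  $\sigma\cdot\sigma'=\sigma^2\leqslant0$, and the sections are disjoint.
  Their complement is a $\mathbb G_m$-bundle.  A hypersurface in~$Z$ missing
  the two image points pulls back to a multisection of this bundle, so after
  a base change $P=W\times\PP^1$ with both sections constant.  By the
  Rigidity Lemma the morphism factors through~$\PP^1$.
\end{proof}

\section{Lines}
\label{sec:lines}
For $m\geqslant1$, let $\cP_m$ be the quotient stack of
$\C^2\setminus\{0\}$ by the action $(r,q)\mapsto(tr,t^mq)$ of~$\C^*$.  The
point $\infty=\{r=0\}$ has isotropy~$\mu_m$.  Line bundles on~$\cP_m$ are
written $\cO(c)$, $c\in\frac1m\ZZ$, where $q$ and $r^m$ span the sections
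of~$\cO(1)$.  Every vector bundle on~$\cP_m$ is a sum of line
bundles~\cite{MT}.

A \emph{line} is a map $f\colon\cP_m\to\cZ$ of degree one that is injective
on isotropy groups.  We regard $\infty$ as a marked point and say that the
line is \emph{twisted} if $m>1$.  Since $T\cP_m=\cO(1+1/m)$, every line is
tangent to~$D$.  A twisted stable map of genus zero and degree one with one
marked point has irreducible domain, because a contracted end of the tree of
components would be unstable.  Hence lines form a proper stack.

Let $H$ be an irreducible component of this stack, $\cU\to H$ the universal
curve, $\sigma\subset\cU$ the locus of marked points and
$\ev\colon\cU\to\cZ$ the evaluation.  In a chart at $f(\infty)$, the fixed
set of~$\mu_m$ has codimension~$2k$ and dimension $2d-1$, where
\begin{equation*}
  d+k=n+1,\qquad d\geqslant1,
\end{equation*}
and $k\geqslant1$ precisely when the line is twisted.  Evaluation
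at~$\infty$ maps $H$ to a smooth stack~$S$ of dimension $2d-1$, which is
locally a finite quotient of this fixed set.  We write $H_a$ and $\cU_a$ for
the fibres of $H$ and~$\cU$ over $a\in S$.

A line lifts to a map $\hat f\colon\C^2\setminus\{0\}\to\cY$ with $\hat
f(tr,t^mq)=t^m\hat f(r,q)$.  The partial derivatives of~$\hat f$ give a
homomorphism
\begin{equation}
  \label{eq:euler}
  \cO(1/m)\oplus\cO(1)\longrightarrow f^*\cT
\end{equation}
whose image contains~$e$.  Put $u=\partial\hat f/\partial q$.  Away
from~$\infty$ this is a lift of the tangent vector of the line.  The
coordinates are unique up to $r\mapsto\alpha r$, $q\mapsto\beta q+\gamma
r^m$, so $\partial/\partial q$ spans a line bundle~$\cN$ on~$\cU$, and we
have $u\colon\cN\to\ev^*\cT$.  Now $\cN$ has degree one on the fibres, and
along~$\sigma$ it is trivialised by $q\,\partial/\partial q$.  As $L$ is also
numerically trivial on $\sigma\cap\cU_a$, we obtain
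\begin{equation}
  \label{eq:N}
  \deg\cN=\deg L\quad\text{on every complete curve in $\cU_a$.}
\end{equation}

For manifolds the next result is contained in~\cite{Kebekus,BKK}.

\begin{lemma}
  \label{lem:dim}
  \textup{(a)} Each component of~$\cU_a$ has dimension at least $n+k$, and
  $\ev$ has finite fibres on $\cU_a\setminus\sigma$.

  \textup{(b)} The map $\ev\colon\cU\to\cZ$ is surjective.  If $I\subset Z$
  has codimension at least two, then so does $\ev^{-1}(I)\setminus\sigma$.
\end{lemma}

\begin{proof}
  The non-trivial eigenvalues of a generator of~$\mu_m$ on~$T$ form $k$
  inverse pairs, so its age is~$k$.  Riemann--Roch gives
  $\chi(f^*T)=(2n+1)+(n+1)-k$.  The marked curve has a two-dimensional
  automorphism group, so $\dim H\geqslant3n-k$.  Subtracting $2d-1$ and
  adding one gives the bound in~(a).  Finiteness follows from
  Lemma~\ref{lem:bb}.

  Let $B$ be a component of a fibre of~$\ev$ on $\cU\setminus\sigma$.  Near
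  a general point of~$B$ we have a family $f_t$ of lines, which we may
  parametrise so that $f_t(x)$ is constant for a fixed $x\ne\infty$.  Then
  $\theta(\partial f/\partial t)$ is a section of~$\cO(1)$.  If $\zeta$ is a
  coordinate at~$x$ and $L$ is trivialised near~$f(x)$, the identity
  $\theta(\partial f/\partial\zeta)=0$ gives
  \begin{equation*}
    \frac\partial{\partial\zeta}\,\theta\Bigl(\frac{\partial f}{\partial
    t}\Bigr)=d\theta\Bigl(\frac{\partial f}{\partial\zeta},\frac{\partial
    f}{\partial t}\Bigr).
  \end{equation*}
  So the section has a double zero at~$x$ and vanishes identically.
  Evaluating at~$\infty$, we see that the image of~$B$ in~$S$ is tangent to
  the contact distribution of~$S$, and so has dimension at most $d-1$.
  By~(a), $\dim B\leqslant d-1$.  But
  \begin{equation*}
    \dim\cU\geqslant3n-k+1=(2n+1)+(d-1),
  \end{equation*}
  and (b) follows.
\end{proof}

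Call a line \emph{free} if the sections of~$f^*T$ span its general fibre.
By Lemma~\ref{lem:dim}(b), the general member of every component~$H$ is
free, and effective divisors have non-negative degree on all lines.

\begin{lemma}
  \label{lem:free}
  Let $f$ be a free line and $x\ne\infty$.  The summands of~$f^*\cT$ have
  degrees in $[0,1]$.  Those of degree one span a subbundle~$A$ of rank~$d$,
  and those of positive degree span~$A^\perp$.  Moreover\textup:
  \begin{enumerate}
  \item[(i)] $u$ takes values in~$A$, and $e$ in~$A^\perp$\textup;
  \item[(ii)] the sections of $f^*\cT$ vanishing at~$\infty$ are mapped
    isomorphically onto~$A_x^\perp$ by evaluation at~$x$\textup;
  \item[(iii)] as $\hat f$ varies with its value at a point over~$x$ fixed,
    the first variations of~$u$ at that point fill out~$A_x$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  As $H^1(\cO)=0$, the bundle $f^*\cT$ is generically spanned by sections,
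  so its summands have degree $c\geqslant0$.  The form $\omega$ matches
  degree~$c$ with degree $1-c$.  There are $2d$ summands of integral degree,
  since these are the ones on which $\mu_m$ acts trivially.  This proves the
  first statements, and (i) follows from~\eqref{eq:euler}.

  A summand with $0<c<1$ has a one-dimensional space of sections, spanned
  by~$r^{mc}$.  This gives~(ii).  Since $H^1(f^*\cT)=0$, the homogeneous
  maps near~$\hat f$ form a manifold with tangent space $H^0(f^*\cT)$, and
  evaluation at $(1,0)$ is a submersion.  Take $x=\{q=0\}$.  The sections
  vanishing at~$x$ are the products~$qs$ with $s\colon\cO(1)\to A$, and the
  corresponding variation of~$u$ is~$s$.
\end{proof}

\section{Twisted Lines}
\label{sec:twisted}
Suppose two lines pass through $z\in Z_0$, at points other than their marked
points.  We say that they are \emph{orthogonal} at~$z$ if $\omega(u,u')=0$
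there.  Equivalently, $d\theta$ vanishes on their tangent vectors.

\begin{proposition}
  \label{prop:orthogonal}
  Two twisted lines are orthogonal wherever they meet in~$Z_0$.
\end{proposition}

\begin{proof}
  The two lines and their meeting point~$z$ define a point of the proper
  stack
  \begin{equation*}
    \cU_a\times_{\cZ}\cU'_{a'}.
  \end{equation*}
  Since $\cZ$ is smooth, Lemma~\ref{lem:dim}(a) shows that every component
  of this stack has dimension at least
  \begin{equation*}
    (n+k)+(n+k')-(2n+1)=k+k'-1\geqslant1.
  \end{equation*}
  So there is a non-constant map from a smooth projective curve~$W$ whose
  image contains the given point.  The induced map $W\to Z$ is not constant,
  because $\ev$ has finite fibres over~$z$ on both $\cU_a$ and~$\cU'_{a'}$.
  Thus $\deg L>0$ on~$W$.  Now $\omega(u,u')$ is a holomorphic section of
  $L\otimes\cN^{-1}\otimes(\cN')^{-1}$ over~$W$.  By~\eqref{eq:N} this
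  bundle has degree $-\deg L$, so the section is zero.
\end{proof}

We state the next result so that it also applies to untwisted lines, as this
will be needed in~\S\ref{sec:existence}.

\begin{proposition}
  \label{prop:divisor}
  Let $\mathcal H$ be a non-empty union of components of the stack of lines.
  Suppose that any two free lines in~$\mathcal H$ are orthogonal wherever
  they meet in~$Z_0$.  Then there is a non-zero effective divisor~$E$ on~$Z$
  which has degree zero on every line in~$\mathcal H$.
\end{proposition}

\begin{proof}
  Let $f$ and $f'$ be free lines in~$\mathcal H$ through $z\in Z_0$.  Choose
  lifts with $\hat f(1,0)=\hat f'(1,0)=\hat z$, and let $A_z$ and $A'_z$ be
  the corresponding subspaces of~$\cT_z$.  We claim that
  \begin{equation}
    \label{eq:A}
    A_z=A'_z .
  \end{equation}

  Differentiating the equation $\omega(u,u')=0$ with respect to~$\hat f'$
  and using Lemma~\ref{lem:free}(iii), we find
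  \begin{equation}
    \label{eq:perp}
    u\in(A'_z)^\perp .
  \end{equation}
  This holds for every pair of free lines in~$\mathcal H$ meeting in~$Z_0$.
  Consider the maps near~$\hat f'$ with the same value at~$(0,1)$.  They form
  a manifold, since sections of $(f')^*\cT$ span the $\mu_{m'}$-invariant
  part of the fibre at~$\infty$.  By Lemma~\ref{lem:free}(ii), evaluation at
  $(1,0)$ embeds this manifold as a germ $V\subset\cY$ through~$\hat z$.
  The tangent space at each point of~$V$ is $(A')^\perp$ for the
  corresponding line.

  Let $\widetilde V$ be the set of maps near~$\hat f$ whose value at $(1,0)$
  lies in~$V$.  It is the inverse image of~$V$ under a submersion.  The
  reparametrisations $q\mapsto q+tr^m$ define a flow on the space of maps,
  and evaluation at $(1,0)$ sends its generator to~$u$.  By~\eqref{eq:perp}
  the generator is tangent to~$\widetilde V$ at every point.  Therefore
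  $\hat f(1,t)\in V$ for all small~$t$.

  It follows that some component of $\cU'_{a'}\times_{\cZ}\cP_m$ through the
  given point dominates~$\cP_m$.  Choose a smooth projective curve~$W$
  mapping to this component, passing through the point and
  dominating~$\cP_m$.  Let $\delta>0$ be the degree of~$L$ on~$W$.  The
  pull-back of $f^*\cT/A$ to~$W$ is a sum of line bundles of degree less
  than~$\delta$, whereas $\cN'$ has degree~$\delta$ by~\eqref{eq:N}.  Hence
  $u'\in A_z$.  Differentiating with respect to~$\hat f'$ once more gives
  $A'_z\subset A_z$, and \eqref{eq:A} follows by symmetry.

  The spaces $A_z^\perp/\langle e\rangle$ thus define a distribution of
  corank $d\geqslant1$ on a Zariski open subset of~$Z_0$, and this
  distribution is the same for all components of~$\mathcal H$.  The germs $V$
  project to integral manifolds of full dimension, and these are open in
  components of the algebraic sets $\ev(\cU_a)$.  So we have a foliation with
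  algebraic leaves.  Its general leaves are the fibres of a rational map, and
  we may choose a non-constant rational function~$\varphi$ on~$Z$ that is
  constant along them.  Let $E$ be the divisor of zeros of~$\varphi$ and let
  $I$ be its set of indeterminacy, which has codimension at least two.

  Let $H$ be a component of~$\mathcal H$.  For general~$a$, the function
  $\varphi\circ\ev$ is a non-zero constant on each component of~$\cU_a$, so
  \begin{equation*}
    \cU_a\cap\ev^{-1}(E)\subset\ev^{-1}(I).
  \end{equation*}
  If the lines are untwisted, a general one is free and so misses~$I$.  It
  then misses~$E$ too.  If they are twisted, then $\dim H_a\geqslant
  n+k-1\geqslant1$.  Let $P$ be the ruled surface over the normalisation of
  a general complete curve in~$H_a$.  By Lemma~\ref{lem:dim}(b), only
  finitely many points of $P\setminus\sigma$ map to~$I$.  As $E$ is $\mathbb
  Q$-Cartier, its pull-back to~$P$ is a multiple $c\sigma$.  This pull-back
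  has degree zero on the contracted curve~$\sigma$, and $\sigma^2<0$ by
  Lemma~\ref{lem:bb}.  Hence $c=0$, as required.
\end{proof}

\section{Conics}
\label{sec:conics}
A \emph{conic} is a twisted stable map of genus zero and degree two with no
marked points.  By stability, either its domain is~$\PP^1$ or it consists of
two lines joined at their marked points.  In the second case the node and
the two lines are all twisted or all untwisted.  For a conic
$f\colon\PP^1\to\cZ$ the form $f^*\theta$ is a section of a trivial bundle;
if it is non-zero we say that $f$ is \emph{transverse}.

A \emph{twistor line} is a map $f\colon\PP^1\to Z_0$ with
$f^*T\cong\cO(2)\oplus2n\cO(1)$.  This is a conic with
$f^*\cT\cong(2n+2)\cO(1)$.  Since $H^1(f^*T(-2))=0$, its deformations pass
through two general points, and their tangent vectors are dense in~$TZ_0$.
In particular, a general deformation is transverse.

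For a conic with domain~$\PP^1$ and points $x,y\in\PP^1$, set
\begin{gather*}
  \kappa=(\zeta_x-\zeta_y)^2\,\partial_\zeta|_x\otimes\partial_\zeta|_y,\\
  \xi=(f^*\theta\otimes df)(\kappa)\in L_{f(x)}\otimes T_{f(y)},\qquad
  b=(1\otimes\theta)(\xi)\in L_{f(x)}\otimes L_{f(y)}.
\end{gather*}
These do not depend on the affine coordinate~$\zeta$, and $b$ is symmetric in
$x$ and~$y$.  The tensors and the following lemma come
from~\cite{OpenAI,HLW1}.

\begin{lemma}
  \label{lem:extend}
  Consider a family of conics over a disc, with two sections $x$ and~$y$,
  whose domains are smooth away from the origin.  If the central conic has
  no twisted node, then $\xi$ extends holomorphically over the origin.  If it
  has an untwisted node, then $b$ vanishes there.
\end{lemma}

\begin{proof}
  Only the nodal case needs proof.  We may write the family of domains as
  $vw=s^N$ in $\PP^1\times\PP^1$, with $s$ the coordinate on the disc.  Let
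  $K$ be the relative dualising sheaf.  Then
  \begin{equation*}
    s^N\kappa=(v_xw_y+v_yw_x-2s^N)\,(v\partial_v)|_x\otimes(v\partial_v)|_y
  \end{equation*}
  is a holomorphic section of $K^{-1}\boxtimes K^{-1}$.  The bundle
  $K\otimes f^*L$ is trivial, so the relative form $f^*\theta$ is $\tau(s)$
  times a generator.  Near the node it is a combination of $dv$ and~$dw$, and
  so lies in $(v,w)\,dv/v$.  Therefore $s^N$ divides~$\tau$.  Thus $\xi$ is
  holomorphic, and $b$ is divisible by $\tau^2/s^N$.
\end{proof}

For the rest of this section suppose that $Z$ has a twistor line.  Let $\cK$
be the component of the stack of conics that contains it, and let
$\cC\to\cK$ be the universal curve.  The map $\cC\times_{\cK}\cC\to Z\times
Z$ is surjective and generically finite.

\begin{proposition}
  \label{prop:nodes}
  Every non-zero effective divisor has positive degree on the conics
  of~$\cK$, and none of these conics has a twisted node.
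\end{proposition}

\begin{proof}
  Given such a divisor~$E$, choose a conic in~$\cK$ joining a point of~$E$
  to a point outside~$E$.  One of its components meets~$E$ without being
  contained in it.  Any other component is a line, on which $E$ has
  non-negative degree.  This proves the first statement.  If some conic
  in~$\cK$ consisted of two twisted lines, then Propositions
  \ref{prop:orthogonal} and~\ref{prop:divisor} would give a non-zero
  effective divisor of degree zero on it.
\end{proof}

The descent in the next proof is an argument of Hwang \&\ Mok~\cite{HM}, in
the form used by Fu~\cite{Fu}.  We add a variant for the case when the conics
never break.

\begin{proposition}
  \label{prop:descent}
  If $Z_0$ is simply-connected, then $b$ is the pull-back of a section of
  $L\boxtimes L$ on $Z\times Z$.
\end{proposition}

\begin{proof}
  Let $Q$ be the normalisation of $Z_0\times Z_0$ in the function field of
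  $\cC\times_{\cK}\cC$.  A disc transverse to a divisor of~$Q$ at a general
  point lifts, after a base change, to the proper stack
  $\cC\times_{\cK}\cC$.  By Proposition~\ref{prop:nodes} and
  Lemma~\ref{lem:extend}, $\xi$ has no pole along the divisor.  So $\xi$
  and~$b$ are holomorphic on~$Q$.

  Regard $b$ as a multi-valued section over $Z_0\times Z_0$.  We show that
  its branches have trivial monodromy about each prime divisor~$P$.  The
  result then follows from purity of the branch locus and normality
  of~$Z\times Z$.  As $b$ is symmetric, we may assume that $P$ dominates the
  first factor.  Its fibre $P_z$ over a general point~$z$ is a divisor, and
  has positive degree on the conics of~$\cK$.

  Suppose first that $\cK$ contains a pair of lines.  They are untwisted,
  and $P_z$ has positive degree on one of them.  Let $g\colon\PP^1\to Z_0$
  be a general deformation of this line.  By Lemma~\ref{lem:free} we have
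  $e\in A^\perp=A$, so $\theta\colon g^*T\to g^*L$ factors through the
  trivial bundle $g^*\cT/A$.  On each irreducible component of the pull-back
  of~$Q$ to $\{z\}\times\PP^1$, the image of~$\xi$ in this trivial bundle is
  constant.  Hence each branch of~$b$ is single-valued along
  $\{z\}\times\PP^1$.

  Now suppose that every conic of~$\cK$ has domain~$\PP^1$.  Lift a conic to
  a map $\hat f\colon\C^2\setminus\{0\}\to\cY$ which is homogeneous of degree
  two, and choose linear coordinates $(r,q)$ with $x=\{r=0\}$.  Then $\hat
  f^*\lambda=\tau(r\,dq-q\,dr)$ for a constant~$\tau$.  If $L_{f(x)}$ is
  trivialised by $\hat f(0,1)$, then
  \begin{equation}
    \label{eq:xi}
    \xi=\tau\,df(r\partial_q),\qquad b=\tau^2r^2 .
  \end{equation}
  The square of $\partial\hat f/\partial q$ defines an element
  \begin{equation*}
    \psi\in L_{f(x)}\otimes(S^2\cT\otimes L^{-1})_{f(y)}
  \end{equation*}
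  which does not depend on the coordinates, and $(\theta\otimes\theta)
  (\psi)=b$.  As no conic breaks, $\psi$ is holomorphic on~$Q$.  Let $g$ be a
  general twistor line in~$\cK$.  The bundle $g^*(S^2\cT\otimes L^{-1})$ is
  trivial, so again each branch of~$b$ is single-valued along
  $\{z\}\times\PP^1$.

  In both cases $g$ is a general free curve on which $P_z$ has positive
  degree.  The curves $\{z\}\times g(\PP^1)$ therefore meet~$P$ transversely
  at general points and fill out a neighbourhood of such a point.  So the
  monodromy about~$P$ is trivial.
\end{proof}

We finish by expanding along the diagonal, as in~\cite{OpenAI,Fu}.

\begin{theorem}
  \label{thm:smooth}
  Let $Z$ be a Fano contact orbifold that has a twistor line.  If $Z_0$ is
  simply-connected, then $Z$ is smooth, and is isomorphic as a contact
  manifold to the projectivised minimal nilpotent orbit $\PP(\Omin)$ of a
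  complex simple Lie algebra.
\end{theorem}

\begin{proof}
  We first check that, for general~$z$, each local branch of $\xi(z,\cdot)$ is
  a contact vector field.  Consider the manifold of lifts~$\hat f$ of
  transverse twistor lines for which $\hat f(0,1)$ is a fixed point over~$z$
  and $\tau=1$.  By homogeneity, the pull-back of~$\lambda$ to the product of
  this manifold with $\C^2\setminus\{0\}$ is
  \begin{equation*}
    r\,dq-q\,dr+r^2\lambda_0+rq\lambda_1+q^2\lambda_2,
  \end{equation*}
  where the $\lambda_i$ are one-forms on the first factor.  At $(0,1)$,
  vectors tangent to the first factor map to zero.  Inserting them in
  $\lambda$ gives $\lambda_2=0$, and inserting them in
  $d\lambda(\partial_r,\cdot)$ gives $\lambda_1=0$.  What remains is
  preserved by $r\partial_q$.  The map to~$\cY$ is a submersion where
  $r\ne0$, so our claim follows from~\eqref{eq:xi}.

  A contact vector field is determined by its image under~$\theta$, and every
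  section of~$L$ arises in this way.  Proposition~\ref{prop:descent}
  therefore gives an element $\eta\in H^0(Z,L)\otimes\g$, where $\g$ is the
  Lie algebra of contact vector fields on~$\cZ$, such that
  \begin{equation*}
    \eta(f(x),f(y))=(\zeta_x-\zeta_y)^2\,\theta(f'(x))\otimes f'(y)
  \end{equation*}
  on a general twistor line of~$\cK$.  The tangent vectors of these curves
  are dense in~$TZ_0$.  So, for general~$z$, the Taylor expansion of
  $\eta(\cdot,z)$ at~$z$ begins with the quadratic term
  $v\mapsto\theta(v)\otimes v$.  By continuity the same is true at every
  point~$z$ of every chart.

  All Taylor coefficients of $\eta(\cdot,z)$ take values in the subspace
  $\g(z)\subset T_z$ spanned by the fields of~$\g$.  Hence $\g(z)$ contains
  every $v$ with $\theta(v)\ne0$, and so $\g(z)=T_z$.  But the isotropy group
  at~$z$ fixes $\g(z)$ pointwise, so it is trivial.  Thus $Z$ is a
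  homogeneous Fano contact manifold, and the last assertion is Boothby's
  classification~\cite{Boothby}; see also~\cite{Wolf,Beauville}.
\end{proof}

\section{Existence of Twistor Lines}
\label{sec:existence}
This section is not needed when $Z$ is already known to be a twistor space.
We begin with a version of Mori's theorem~\cite{Mori}.  Bend-and-break on
stacks is due to Chen \&\ Tseng~\cite{CT}; here we have to keep the number of
twisted points down to one.

\begin{lemma}
  \label{lem:Mori}
  Each extremal ray~$R$ of the cone of curves of~$Z$ contains the class of a
  line or of a conic with domain~$\PP^1$.
\end{lemma}

\begin{proof}
  Let $\phi$ be the contraction of~$R$.  Choose a smooth projective curve~$C$
  of genus at least two and a non-constant map $C\to\cZ$ contracted
  by~$\phi$.  Reduce all these data modulo a large prime.  After composition
  with a power of Frobenius, the map deforms non-trivially with the image of
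  one marked point fixed.  By the Rigidity Lemma, some limit in the stack of
  twisted stable maps has a tree of rational curves attached to~$C$.  An end
  of this tree has at most two special points, so it is not contracted, and
  it is twisted at most at its node.  We obtain a non-constant map
  $f\colon\cP_m\to\cZ$, injective on isotropy groups and contracted
  by~$\phi$.

  Take such a map of least degree~$\delta$, and define $k$ and~$d$ as
  in~\S\ref{sec:lines}.  Mark $\infty$ and a second point with a different
  image.  The twisted stable maps with the same values at these two points
  form a proper stack whose dimension at~$f$ is at least
  \begin{equation*}
    \chi(f^*T)-1-(2d-1)-(2n+1)=(n+1)(\delta-2)+k.
  \end{equation*}
  If this is positive, Lemma~\ref{lem:bb} gives a reducible member.  It has
  at least two ends, and no end is contracted, since the marked points have
  different images.  An end not containing~$\infty$ is then a map of the same
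  kind and of smaller degree.  So either $\delta=1$, or $\delta=2$ and $m=1$.
  These maps form a stack of finite type over the ring of definition.  As
  they exist at a dense set of closed points of its spectrum, they exist in
  characteristic zero.
\end{proof}

\begin{proposition}
  \label{prop:existence}
  Every Fano contact orbifold has a twistor line.
\end{proposition}

\begin{proof}
  It is enough to find a component~$\cK$ of the stack of conics, with general
  domain~$\PP^1$, for which $\cC\times_{\cK}\cC\to Z\times Z$ is generically
  finite.  Indeed $\dim\cK\geqslant4n$, so this map is then dominant.  For a
  general member, $f^*T$ is therefore ample of degree $2n+2$, and the image
  of~$f$ avoids the singular set.

  If some extremal ray contains no line, then it contains a conic that cannot
  break, and Lemma~\ref{lem:bb} gives the required finiteness.  So we may
  assume that every extremal ray contains a line.

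  We claim that there are then no twisted lines.  Otherwise Propositions
  \ref{prop:orthogonal} and~\ref{prop:divisor} give a non-zero effective
  divisor~$E$ of degree zero on all twisted lines.  Choose an extremal
  ray~$R$ with $E\cdot R>0$, and let $\phi$ be its contraction.  For a
  component of twisted lines, $E$ is numerically trivial on each~$\cU_a$,
  since it has degree zero on the fibres and on~$\sigma$.  Hence $\phi$ is
  finite on the sets $\ev(\cU_a)$.  These cover~$Z$, and their components
  have dimension at least $n+1$.  Comparing dimensions in a chart, we see
  that the fibres of~$\phi$ have dimension at most~$n$.  On the other hand,
  by Lemma~\ref{lem:dim} the lines in~$R$ through any point sweep out a set
  of dimension at least~$n$.  So $\phi$ is equidimensional with fibres of
  dimension~$n$.

  A general fibre is log terminal with anticanonical class $(n+1)L$, and so
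  is $(\PP^n,\cO(1))$ by~\cite{Fujita}.  An equidimensional projective
  morphism of normal varieties, with a relatively ample line bundle and this
  general fibre, is a projective bundle \cite[Proposition~4.10]{AD}.  Near
  any point of~$Z$ we therefore have $n$~coordinate vector fields along the
  fibres, and these lift to independent invariant vector fields in a chart.
  As $H^0(\PP^n,\Omega^1(1))=0$, they span a Lagrangian subspace of~$D$,
  which the isotropy group fixes pointwise.  A symplectic transformation of
  finite order with this property is the identity.  Thus $Z$ is smooth,
  contradicting the existence of a twisted line.

  The cone of curves is generated by lines, so no non-zero effective divisor
  has degree zero on all of them.  By Proposition~\ref{prop:divisor} there
  are two free lines meeting in~$Z_0$ whose tangent vectors $v_1$, $v_2$
  satisfy $d\theta(v_1,v_2)\ne0$.  As in~\cite{OpenAI,HLW2}, we smooth their
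  union.  Freeness gives a family of conics~$f_s$ with domains $vw=s$, and in
  a local trivialisation of~$L$,
  \begin{equation*}
    \frac1{2\pi i}\oint_{\lvert v\rvert=\varepsilon}f_s^*\theta
    =\pm s\,d\theta(v_1,v_2)+O(s^2).
  \end{equation*}
  So $f_s$ is transverse for small $s\ne0$.  Let $\cK$ be a component
  containing these conics.  Suppose the fibre of $\cC\times_{\cK}\cC\to
  Z\times Z$ through a general point contained a complete curve through that
  point.  By Lemma~\ref{lem:extend}, $b$ would be a non-zero holomorphic
  function on this curve, vanishing at every nodal conic.  There would thus
  be no nodal conics on the curve, contrary to Lemma~\ref{lem:bb}.
\end{proof}

\section{Contact Structures}
\label{sec:contact}
Let $\g$ be a complex simple Lie algebra other than $\mathfrak{sl}(2)$.  The
group of contact automorphisms of $\PP(\Omin)$ is $\Aut(\g)$, and $L^{-1}$ is
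the tautological bundle.  Say that a finite group $\Gamma\subset\Aut(\g)$ is
\emph{admissible} if its isotropy groups on $\PP(\Omin)$ act trivially on the
fibres of~$L$.  This means that whenever $\gamma\in\Gamma$ has an eigenvector
in~$\Omin$, the eigenvalue is~$1$.

\begin{table}[htbp]
  \begin{center}
    \renewcommand{\arraystretch}{1.25}
    \begin{tabular}{|c|c|c|c|}
      \hline
      $\g$&$\Gamma$&$\g^\Gamma$&Wolf space\\
      \hline\hline
      $\mathfrak{sp}(r)$, $r\geqslant2$&$\Gamma\subset(\ZZ/2)^{r-1}$&
      $\bigoplus_i\mathfrak{sp}(r_i)$&$\mathbb HP(r-1)$\\
      $\mathfrak{sl}(2r)$, $r\geqslant2$&$\ZZ/2$&$\mathfrak{sp}(r)$&
      $\Gr_2(\C^{2r})$\\
      $\mathfrak{so}(r)$, $r\geqslant7$&$\ZZ/2$&$\mathfrak{so}(r-1)$&
      $\widetilde{\Gr}_4(\mathbb R^r)$\\
      $\mathfrak{so}(8)$&$\ZZ/3$ or $S_3$&$\g_2$&
      $\widetilde{\Gr}_4(\mathbb R^8)$\\
      $\g_2$&$\ZZ/3$&$\mathfrak{sl}(3)$&$G_2/\SO(4)$\\
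      $\mathfrak f_4$&$\ZZ/2$&$\mathfrak{so}(9)$&$F_4/\SP(3)\SP(1)$\\
      $\mathfrak f_4$&$(\ZZ/2)^2$&$\mathfrak{so}(8)$&$F_4/\SP(3)\SP(1)$\\
      $\mathfrak e_6$&$\ZZ/2$&$\mathfrak f_4$&$E_6/\SU(6)\SP(1)$\\
      \hline
    \end{tabular}
    \medskip
    \caption{The non-trivial admissible groups.  In the first row
    $(\ZZ/2)^{r-1}$ is the group of diagonal sign changes of~$\mathbb H^r$,
    modulo~$\pm1$.}
    \label{tab:list}
  \end{center}
\end{table}

\begin{lemma}
  \label{lem:groups}
  Up to conjugacy, the non-trivial admissible groups are those in
  Table~\ref{tab:list}.
\end{lemma}

\begin{proof}
  Let $\mathbb T$ be a maximal torus of the adjoint group, and let $\mathbb
  T_0$ be the subgroup on which all long roots are trivial.  The fixed points
  of~$\mathbb T$ on $\PP(\Omin)$ are the long root spaces.  For
  $\gamma\in\mathbb T$, each component of the fixed set of~$\gamma$ contains
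  one of them.  So $\gamma$ satisfies the eigenvalue condition exactly when
  it lies in~$\mathbb T_0$.  This group is trivial in the simply-laced case,
  and is $\ZZ/2$, $(\ZZ/2)^{r-1}$, $(\ZZ/2)^2$ and $\ZZ/3$ for types $B_r$,
  $C_r$, $F_4$ and~$G_2$.

  In these four types every automorphism is inner, so each element of an
  admissible~$\Gamma$ is conjugate into~$\mathbb T_0$.  For~$C_r$, the
  inverse image of~$\Gamma$ in the symplectic group has exponent two and so
  is diagonal.  For $B_r$ with $r\geqslant3$, the non-trivial elements
  of~$\Gamma$ commute and are negatives of reflections.  The product of two
  distinct ones is not of this form, so $\lvert\Gamma\rvert\leqslant2$.
  For~$F_4$, the non-trivial elements have trace~$-6$ on the
  $26$-dimensional representation.  The sum of the traces over~$\Gamma$ is
  non-negative, so $\lvert\Gamma\rvert\leqslant4$.  Two commuting semi-simple
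  elements of~$F_4$ lie in a torus, so $\Gamma$ is conjugate into~$\mathbb
  T_0$.  For~$G_2$, the trace on the $7$-dimensional representation is~$-2$,
  which gives $\lvert\Gamma\rvert\leqslant3$.

  If $\g$ is simply-laced, then $\Gamma$ injects into the group of outer
  automorphisms.  A non-trivial $\gamma\in\Gamma$ is conjugate to $\rho t$,
  where $\rho$ is a diagram automorphism of the same order and $t\in\mathbb
  T^\rho$.  In type~$A_{2r}$, the highest root is $\beta+\rho\beta$ for a
  root~$\beta$, and $\rho$ acts by~$-1$ on its root space.  Since $t^2=1$, so
  does~$\rho t$, and this type is excluded.  In the other types $\rho$ acts
  trivially on the root spaces that it preserves, so $t$ must be trivial on
  the $\rho$-invariant roots.  These generate the $\rho$-invariant part of
  the root lattice.  Hence $t=\rho^{-1}(s)s^{-1}$ for some $s\in\mathbb T$,
  and $\rho t$ is conjugate to~$\rho$.  Conversely, $\rho$ satisfies the
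  eigenvalue condition: $\mathbb T^\rho$ contains a regular one-parameter
  subgroup, so each component of the fixed set of~$\rho$ contains an
  invariant root space.

  It remains to consider $\Gamma\cong S_3$ in type~$D_4$.  We may assume that
  $\Gamma$ contains the diagram automorphism~$\rho$ of order three, whose
  centraliser is $\langle\rho\rangle\times G_2$.  After conjugating by~$G_2$,
  an involution of~$\Gamma$ is $\rho't$, with $\rho'$ a diagram involution
  and $t\in\mathbb T^\rho$.  Then $t$ is trivial on the two simple roots
  fixed by~$\rho'$, and hence on all four.  So $\Gamma$ is the group of
  diagram automorphisms.
\end{proof}

\begin{theorem}
  \label{thm:contact}
  The Fano contact orbifolds are exactly the quotients $\PP(\Omin)/\Gamma$,
  where $\Omin$ is the minimal nilpotent orbit of a complex simple Lie
  algebra $\g\ne\mathfrak{sl}(2)$, and $\Gamma$ is trivial or is given in
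  Table~\ref{tab:list}.
\end{theorem}

\begin{proof}
  Since $Z$ is a log terminal Fano variety, $\Gamma=\pi_1(Z_0)$ is
  finite~\cite{Braun}.  The universal cover of~$Z_0$ extends to a finite
  cover $X\to Z$ with $X$ normal and $Z=X/\Gamma$.  Over a chart $U/G$, the
  variety $X$ is a union of quotients of~$U$ by subgroups of~$G$.  Thus $X$
  is a Fano contact orbifold with simply-connected smooth locus.
  Proposition~\ref{prop:existence} and Theorem~\ref{thm:smooth} give
  $X=\PP(\Omin)$.  The group $\Gamma$ is admissible because $L$ and~$\theta$
  descend to~$Z$, and Lemma~\ref{lem:groups} applies.  Conversely, the fixed
  sets of an admissible group have even codimension, so the quotient is a
  Fano contact orbifold.
\end{proof}

\begin{remark}
  The pairs $(\g^\Gamma,\g)$ in Table~\ref{tab:list} are the shared-orbit
  pairs of~\cite{BK}, apart from $(\g_2,\mathfrak{so}(7))$, whose covering
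  has degree one.  So every Fano contact orbifold is a finite cover of the
  closure of a projectivised nilpotent orbit.  The normalisation of any such
  closure satisfies all our hypotheses except possibly that of having
  quotient singularities, so that hypothesis cannot be dropped.  We do not
  know whether covers of these closures are the only examples when arbitrary
  symplectic singularities are allowed.
\end{remark}

\section{Quaternionic K\"ahler Structures}
\label{sec:qK}
We now return to Riemannian geometry.  Orbifolds are taken to be connected
and effective, and for $n=1$ quaternionic K\"ahler means self-dual Einstein.

\begin{theorem}
  \label{thm:qK}
  Let $M$ be a compact quaternionic K\"ahler orbifold of dimension~$4n$ and
  positive scalar curvature, all of whose isotropy groups lie in~$\SP(n)$.

  Then $M$ is homothetic to a Wolf space, or to the quotient of a Wolf space
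  by one of the groups in Table~\ref{tab:list}.  Conversely, all these
  quotients satisfy the hypotheses.
\end{theorem}

\begin{proof}
  Applying Salamon's construction~\cite{Salamon} in charts, we obtain a
  compact complex contact orbifold~$Z$.  Its contact line bundle~$L$ is
  positive and restricts to the tangent bundle on each twistor sphere.  A
  rotation of a sphere is trivial if and only if it acts trivially on the
  tangent space at a fixed point.  So the hypothesis on isotropy says
  precisely that $L$ descends to the underlying space of~$Z$.  By Baily's
  embedding theorem~\cite{Baily}, $Z$ is projective and $L$ is ample.  Thus
  $Z$ is a Fano contact orbifold, and the fibres over the smooth part~$M_0$
  of~$M$ are twistor lines.

  As $Z_0\to M_0$ is a two-sphere bundle, $\pi_1(M_0)=\pi_1(Z_0)$ is a finite
  group~$\Gamma$.  The universal cover of~$M_0$ extends to an orbifold cover
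  $\widetilde M\to M$, which satisfies the same hypotheses.  By
  Theorem~\ref{thm:smooth}, the twistor space of~$\widetilde M$ is the
  manifold $\PP(\Omin)$.  The isotropy groups of~$\widetilde M$ equal those
  of its twistor space, so $\widetilde M$ is a manifold.  A compact
  quaternionic K\"ahler manifold of positive scalar curvature is determined
  up to homothety by its twistor space \cite{LS,Hitchin}, so $\widetilde M$
  is the Wolf space~\cite{Wolf} of~$\g$.  Finally, a finite group of
  quaternionic isometries of~$\widetilde M$ has isotropy in~$\SP(n)$ exactly
  when it is admissible.  Every finite subgroup of $\Aut(\g)$ is conjugate
  into the compact form, uniquely up to conjugacy there, so
  Lemma~\ref{lem:groups} completes the proof.
\end{proof}

\begin{remark}
  It follows that the associated hyperK\"ahler bundle $\cU(M)$
  of~\cite{Swann} is $\Omin/\Gamma$.  Some condition on the isotropy is
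  necessary: Galicki \&\ Lawson~\cite{GL} construct compact quaternionic
  K\"ahler orbifolds of positive scalar curvature that are not locally
  symmetric.  Theorem~\ref{thm:qK} shows that every orbifold of this kind has
  an isotropy group which rotates a twistor sphere.  In that situation curves
  may have fractional degree, so lines can break, and the arguments
  of~\S\ref{sec:lines} no longer apply.
\end{remark}

\end{document}
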